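\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hk}[1]{|\!|\!|#1|\!|\!|}

\title{Almost prime $k$-tuples with a prescribed\\ number of prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
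\maketitle

\begin{abstract}
Let $\cP(n)$ be the product of an admissible tuple of $k\ge2$ linear forms. Sieve methods show that $\cP(n)$ infinitely often has a bounded number of prime factors, but they do not tell which numbers occur. We prove that there is an absolute constant $C$ such that, for every large $r$ and some $r'$ with $r\le r'<r+C$, the value $\cP(n)$ is infinitely often a product of exactly $r'$ distinct primes. If $k$ has no prime factor up to $C$, then one may take $r'=r$. Thus, for a positive proportion of all $k$, the prime $k$-tuples conjecture becomes true when `$k$ prime factors' is replaced by `exactly $r$ prime factors', for any large $r$. Under the generalized Elliott--Halberstam conjecture we obtain $r'=r$ for all large odd $k$, and $r'\in\{r,r+1\}$ for all large even $k$.
\end{abstract}

\section{Introduction}

\subsection*{State of the art}

\begin{defi}[Admissible tuples]
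Let $L_i(n)=A_in+B_i$, $1\le i\le k$, be distinct linear forms with integer coefficients and $A_i>0$, and let $\cP=L_1\cdots L_k$. The tuple $\cH=\{L_1,\dots,L_k\}$ is \emph{admissible} if no prime divides every value of $\cP$. We write $\cR=\cR(\cH)$ for the set of all $r$ such that $\cP(n)$ is a product of exactly $r$ distinct primes for infinitely many positive integers $n$.
\end{defi}

In this notation the prime $k$-tuples conjecture reads as follows.

\begin{conj}[Dickson--Hardy--Littlewood]\label{DHL}
For every admissible $k$-tuple one has $k\in\cR$.
\end{conj}

By passing to arithmetic progressions, one deduces from Conjecture~\ref{DHL} that $\cR$ consists of all integers $r\ge k$.

The classical approximations to the conjecture assert that $\Omega(\cP(n))\le\varrho_k$ infinitely often. Chen \cite{Chen} obtained $\varrho_2=3$ and Maynard \cite{May3} obtained $\varrho_3=7$. Lewulis \cite{Lew}, improving on \cite{MayK}, reached $\varrho_k=21,25,29,33$ for $k=7,8,9,10$, and smaller values under the generalized Elliott--Halberstam conjecture ($GEH$). In general one may take $\varrho_k=k\log k+O(k)$, see \cite{HR}. None of these results identifies a value which is actually taken. A sieve argument cannot even decide its parity. This suggests a second way of approaching Conjecture~\ref{DHL}.

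\begin{problem}\label{exact}
Given an admissible $k$-tuple, prove that every sufficiently large integer belongs to $\cR$.
\end{problem}

For two forms the parity obstruction has been overcome in several ways. Goldston, Graham, Pintz and Y{\i}ld{\i}r{\i}m \cite{GGPY} showed that $\Omega(n)=\Omega(n+2)=B$ has infinitely many solutions for each $B\ge5$. Recent preprints of OpenAI \cite{OAI} and of L\"u, Wang and Wu \cite{LWW} treat the M\"obius function at shifted primes.

For more forms, Tao and Ter\"av\"ainen \cite{TT1,TT2} studied the residues of the numbers $\Omega(n+i)$. They proved, for instance, that three consecutive integers realize every pattern modulo $3$. These results concern typical integers, whose number of prime factors is unbounded. For long tuples of almost primes, the closest result that we know is Ramar\'e's \cite{Ram}, which locates $\Omega(\cP(n))$ up to an error $o(k\log k)$. We know of no earlier result placing a specified integer in $\cR$ when $k$ is large.

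\begin{center}
Table A. Values taken infinitely often by $\Omega(\cP(n))$; here $r$ is any large integer.\\[1ex]
\begin{tabular}{|l|l|l|}\hline
 & range of $k$ & value \\ \hline
Weighted sieves \cite{HR} & all $k$ & at most $k\log k+O(k)$\\
Ramar\'e \cite{Ram} & $k\to\infty$ & $(1+o(1))\,k\log k$\\
\textbf{This work} & all $k$ & $r+O(1)$\\
\textbf{This work} & positive proportion of $k$ & exactly $r$\\
\textbf{This work}, on $GEH$ & large odd $k$ & exactly $r$\\
\textbf{This work}, on $GEH$ & large even $k$ & $r$ or $r+1$\\ \hline
\end{tabular}
\end{center}

\subsection*{Notation}

Throughout, $\cH$ is an admissible $k$-tuple with $k\ge2$, and $p$ is a prime.
\begin{itemize}
\item $[n]=\{1,\dots,n\}$, and $t\sim x$ means $x<t\le2x$.
\item $\Omega(n)$ and $\omega(n)$ count prime factors with and without multiplicity.
\item $A=A_1\cdots A_k$ and $h_i=AB_i/A_i$. Admissibility gives $(A_i,B_i)=1$, so the integers $h_i$ are distinct.
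\item $G=\Z/k\Z$. We write elements of the group ring $\R[G]$ as $g=\sum_{a\in G}g(a)\zeta^a$. The norm $\|g\|=\sum_a|g(a)|$ is submultiplicative.
\item The \emph{stabilizer} of a subset $\cA$ of an abelian group is $\{a:a+\cA=\cA\}$.
\end{itemize}

\subsection*{The general set-up}

The new entries of Table A all follow from one statement.

\begin{thm}[Main Theorem]\label{MAIN}
There are absolute constants $C$ and $k_0$ with the following property. Let $\cH$ be an admissible $k$-tuple, let $D\ge1$, and let $r$ be sufficiently large in terms of $\cH$ and $D$. Then there exist a divisor $q\le C$ of $k$ and a residue class modulo $q$ all of whose elements in $[r,r+D]$ belong to $\cR(\cH)$. If $GEH$ holds and $k\ge k_0$, then one may take $q\le2$.
\end{thm}

Taking $D=2C$, we get the following.

\begin{cor}\label{COR}
Let $\cH$ be an admissible $k$-tuple.
\begin{enumerate}
\item Among any $C$ consecutive large integers, at least one lies in $\cR$.
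\item If $k$ has no prime factor $p\le C$, then $\cR$ contains all large integers.
\item If $k$ is odd, then $\cR$ contains infinitely many integers of each parity.
\item Assume $GEH$ and let $k\ge k_0$. If $k$ is odd, then $\cR$ contains all large integers. If $k$ is even, then it contains one of any two consecutive large integers.
\end{enumerate}
\end{cor}

Part 2 solves Problem~\ref{exact} for a set of $k$ which has positive density and contains all large primes. Applied to the forms $(k!/i)n+1$, it shows that for such $k$ and each large $r$, infinitely many binomial coefficients $\binom nk$ are products of exactly $r$ distinct primes.

The theorem does not lower any $\varrho_k$. Its threshold for $r$ comes from a compactness argument, and we have not computed $C$. Problem~\ref{exact} is not solved here for even $k$, and we need $GEH$ to allow small odd prime factors of $k$.

\subsection*{Preparing the sieve}

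We give an informal outline. Instead of sieving $k$ forms, we sieve a large system containing many dilated copies $(dL_1(n),\dots,dL_k(n))$ of the tuple. The copies are far more numerous than the forms. Dividing a copy by $d$ removes $k\,\Omega(d)$ prime factors, and we can prescribe $\Omega(d)$ separately for each copy. This reduces the problem to finding the right residue of $\Omega(\cP(n))$ modulo $k$. If some residue were never obtained, we would get functions $Y_i\colon\Z\to G$ for which the sum $\sum_iY_i(m+h_iy)$ misses this residue for all $m$ and all $y\ge1$.

The sieve says little about the joint behaviour of the large prime factors, and we cannot exclude that the $Y_i$ correlate with nilsequences. We play two facts against each other. First, the small prime factors are independent enough that, given all the structure of degree $s$, a typical $Y_i$ still has about $ks^{-3/5}$ possible values. By Kneser's theorem, any obstruction then lives modulo some $q\ll s^{3/5}$. Second, structure of degree much larger than $q$ cannot cause an obstruction modulo $q$, because its fibres are connected. So $s$ may be replaced by $O(s^{3/5})$. We iterate until $s$ and $q$ are bounded.

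Several ingredients are borrowed. Sieving a system of forms related by dilations goes back to Heath-Brown \cite{HB}, and we adjoin fixed prime factors as in \cite{GGPY}. Our system is based on the usual encoding of linear patterns by hypergraphs \cite{FR}; that few points can carry patterns in many directions is familiar from the arithmetic Kakeya problem \cite{GR}. The passage from dilations to a measure-preserving system is modelled on \cite{FH,TT1,TT2}, and sumset estimates are used for a related purpose in \cite{TT2}. Our truncated expansions are of Brun--Hooley type \cite{FoH}.

\subsection*{Distributional claims concerning primes}

The dilation factors are supplied by the following theorem.

\begin{thm}[Green, Tao, Ziegler \cite{GT1,GT2,GTZ}]\label{GTZ}
Let $\psi_1,\dots,\psi_m\colon\Z^n\to\Z$ be non-constant affine-linear forms whose linear parts have non-negative coefficients and are pairwise non-proportional. If their product has no fixed prime divisor, then for large $X$ they are simultaneously prime at $\gg X^n(\log X)^{-m}$ points of $[X]^n$.
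\end{thm}

By $GEH$ we mean the claim $GEH[\vartheta]$ of \cite{Poly} for all $\vartheta<1$. We use it only through the following standard consequence, obtained by splitting the prime factors into short ranges; compare \cite{Poly,Lew}. Fix $0<\delta<\epsilon<1$ and $j\ge0$. Let $f$ be the indicator of the integers in a subinterval of $[1,O(x)]$ which have no prime factor below $x^\delta$ and exactly $j$ distinct prime factors $p\ge x^\epsilon$. Then for all fixed $\vartheta<1$ and $B>0$,
\begin{equation}\label{GEH}
\sum_{d\le x^\vartheta}\max_{(a,d)=1}\Bigl|\sum_{n\equiv a\bmod d}f(n)-\frac1{\varphi(d)}\sum_{(n,d)=1}f(n)\Bigr|\ll\frac{x}{(\log x)^B}.
\end{equation}

\section{Outline of the key ingredients}

Let $K$ be a large integer and $M=K^6$. For $\alpha\in[M]^k$, $i\in[k]$ and $|m|\le(2+\max_l|h_l|)K$, define the \emph{vertex}
\[
b_i(\alpha,m)=\bigl(i,(\alpha_l)_{l\ne i},m\bigr).
\]
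It does not depend on $\alpha_i$. Let $\cV$ be the set of vertices and $N=|\cV|\asymp_\cH M^{k-1}K$.

\begin{prop}[Many copies of one tuple]\label{copies}
Let $K$ be large in terms of $\cH$ and $D$, and let $r\ge2kKM^k$. For every sufficiently large $p_0$ there are integral linear forms $F_b(t)$, $b\in\cV$, with positive leading coefficients and the following properties.
\begin{enumerate}
\item No value of any $F_b$ has a prime factor $p\le p_0$. Modulo each $p>p_0$ every $F_b$ has exactly one root, and these $N$ roots are distinct.
\item Let $r'\in[r,r+D]$ be an integer outside $\cR$. Let $t$ be large, with all the $F_b(t)$ square-free, and let $m,y\in[K]$. Then fewer than $M^k/K$ points $\alpha\in[M]^k$ satisfy
\[
\max_i\omega(F_{b_i}(t))<K\quad\text{and}\quad\sum_i\omega(F_{b_i}(t))\equiv r'\bmod k,
\]
where $b_i=b_i(\alpha,m+h_iy)$.
\end{enumerate}
\end{prop}

Letting $K\to\infty$ will produce a measure-preserving system. We use the following parts of the structure theory of such systems.

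\begin{thm}[Host--Kra, Ziegler]\label{HK}
Let $(X,\mu,T)$ be an invertible ergodic system on a standard probability space, with Host--Kra factors $Z_1\subset Z_2\subset\cdots$.
\begin{enumerate}
\item For bounded real $f$ put
\[
\hk f_{s+1}^{2^{s+1}}=\lim_{Q_1\to\infty}\E_{n_1\le Q_1}\cdots\lim_{Q_{s+1}\to\infty}\E_{n_{s+1}\le Q_{s+1}}\int\prod_{\epsilon\in\{0,1\}^{s+1}}f\circ T^{\epsilon\cdot n}\,d\mu .
\]
If bounded functions $f_l$ tend to $f$ in $L^2$ and $\hk{f_l}_{s+1}\to0$, then $\E[f|Z_s]=0$.
\item For $s\ge2$, the factor $Z_s$ is an extension of $Z_{s-1}$ by a compact connected metrizable abelian group $V_s$. In particular, $\E[f|Z_{s-1}](z)=\int_{V_s}f(\xi\cdot z)\,d\xi$ for bounded $f$ on $Z_s$.
\item There is a probability measure $\lambda$ on $Z_k^k$ such that for all bounded $f_i$,
\[
\lim_{Q\to\infty}\E_{y\le Q}\int\prod_{i=1}^kf_i\circ T^{h_iy}\,d\mu=\int\prod_{i=1}^k\E[f_i|Z_k](z_i)\,d\lambda(z_1,\dots,z_k).
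\]
For $2\le s\le k$, its image $\lambda_s$ on $Z_s^k$ is invariant under $(z_i)_i\mapsto((h_i^l\xi)\cdot z_i)_i$ whenever $\xi\in V_s$ and $0\le l\le s$.
\end{enumerate}
\end{thm}

Part 1 follows from the definition of $Z_s$ and the Cauchy--Schwarz--Gowers inequality \cite[Sections 3--4]{HK}: the function $f$ is orthogonal to the dual functions, whose span is dense in $L^2(Z_s)$. Part 2 is \cite[Theorem 9.5]{HK}. For part 3, the factor $Z_k$ is characteristic for these averages, and $Z_s$ is an inverse limit of $s$-step nilsystems \cite{HK,Z2}. On such a nilsystem $\lambda_s$ is the image of the Haar measure on the nilmanifold of Hall--Petresco sequences; see \cite{Z1} and \cite[Section 5]{BHK}. These sequences include $h\mapsto\xi^{h^l}$ for $l\le s$ and $\xi$ in the $s$-th term of the lower central series. This gives the invariance, which passes to inverse limits.

We now fix a sufficiently large absolute integer $C$, and then a sufficiently large absolute integer $\sigma\ge C$. Put $s_0=k$ and, as long as $s_j>C$, put
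\[
q_j=\lceil s_j^{3/5}\rceil,\qquad s_{j+1}=4q_j\le s_j/2 .
\]
Let $s_\nu\le C$ be the last term. For $j<\nu$, let $I_j\subset G$ be the set of residues of the integers within $q_j/5$ of $s_j$. Then $|I_j|\le q_j/2$.

\begin{defi}[Models]
Let $E\subset G$. A \emph{model avoiding $E$} is a system as in Theorem~\ref{HK}, with measurable functions $Y_i,U_{i,s}\colon X\to G$ and square-integrable functions $g_{i,s}\colon X\to\R[G]$, for $i\in[k]$ and $C\le s\le k$. Writing $\varepsilon_{i,s}=\|g_{i,s}-\zeta^{U_{i,s}}\|$, we require:
\begin{itemize}
\item[(M1)] $\sum_iY_i\circ T^{h_iy}\notin E$ almost everywhere, for each $y\ge1$;
\item[(M2)] $\E[g_{i,s}(a)|Z_s]=1/k$ for all $i,s$ and all $a\in G$;
\item[(M3)] $\sum_i\sum_{j<\nu}\int(\varepsilon_{i,s_j}+\one_{Y_i-U_{i,s_j}\notin I_j})\,d\mu\le k/20$.
\end{itemize}
Let $\cI\subset Z_1$ be the $\sigma$-algebra of $T^h$-invariant sets, where $h=\prod_{i<l}|h_i-h_l|$. The model is \emph{strong} if $k\ge\sigma$ and also:
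\begin{itemize}
\item[(M4)] $\sum_i\int\varepsilon_{i,\sigma}\,d\mu\le e^{-4\sigma}k$;
\item[(M5)] $|\E[\chi^{Y_i-U_{i,\sigma}}|\cI]|\ge e^{-3\sigma}$ almost everywhere, for each $i$ and each $\chi=e^{2\pi\mathrm i/q}$ with $q\mid k$ and $3\le q\le C$.
\end{itemize}
\end{defi}

One should think of $Y_i$ as the number of prime factors of a form, of $U_{i,s}$ as the number of those below $x^{e^{-s}}$, and of $g_{i,s}$ as a short divisor sum approximating $\zeta^{U_{i,s}}$.

\begin{prop}[Existence of models]\label{model}
Let $E\subset G$. Suppose that for arbitrarily large $r$, every element of $E$ is the residue of an integer in $[r,r+D]\setminus\cR$. Then there is a model avoiding $E$. If $GEH$ holds and $k\ge\sigma$, then there is a strong one.
\end{prop}

\begin{prop}[Sums in a model]\label{sums}
If there is a model avoiding $E$, then $E$ is disjoint from a coset of a subgroup of $G$ of index at most $C$. If the model is strong and $k\ge k_0$, then the index may be taken to be at most $2$.
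\end{prop}

\begin{proof}[Proof of Theorem~\ref{MAIN}]
Suppose that the conclusion fails for infinitely many $r$. For infinitely many of these, the integers in $[r,r+D]\setminus\cR$ have the same set $E$ of residues modulo $k$. This set meets every coset of every subgroup of index at most $C$ (at most $2$ in the conditional case). That contradicts Propositions~\ref{model} and~\ref{sums}.
\end{proof}

\section*{Lemmata}

We need the fundamental lemma of the sieve with explicit dependence on the dimension.

\begin{lemma}[{\cite[Theorem 6.9]{FI}}]\label{FL}
Consider a finite sequence of integers of which $f(d)X+r_d$ are divisible by $d$, for square-free $d$ composed of primes below $z$. Suppose that $f$ is multiplicative, $0\le f(p)<1$, and
\[
\prod_{w\le p<z}(1-f(p))^{-1}\le2\Bigl(\frac{\log z}{\log w}\Bigr)^\kappa\qquad(2\le w<z).
\]
If $u\ge9\kappa+1$, then the number of terms with no prime factor below $z$ is
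\[
\bigl(1+O(e^{9\kappa-u})\bigr)X\prod_{p<z}(1-f(p))+O\Bigl(\sum_{d\le z^u}|r_d|\Bigr),
\]
with absolute implied constants.
\end{lemma}

\begin{lemma}\label{kneser}
Let $\cA_1,\dots,\cA_n\subset G$ be non-empty, and let $H$ be the stabilizer of their sum. Then fewer than $[G:H]$ of these sets meet more than one coset of $H$. If $q$ is a positive integer and at least $2q$ of the sets have $k/q$ or more elements, then $[G:H]\le2q$.
\end{lemma}

\begin{proof}
Kneser's theorem gives $k\ge|H|+\sum_i(|\cA_i+H|-|H|)$, and the first claim follows. Keeping only $2q$ large sets on the right, we get $k\ge2k-(2q-1)|H|$, which gives the second.
\end{proof}

The next lemma is the main new tool. It concerns a sum of $k$ functions whose arguments are only $(s+1)$-wise independent. If the arguments lie in a connected group and the values lie in a small group, then the sum takes every value that it would take under full independence.

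\begin{lemma}[Sums on a connected group]\label{connected}
Let $V$ be a compact connected metrizable abelian group. Let $\xi_0,\dots,\xi_s\in V$ be independent and Haar distributed, and put $\pi_i=\sum_{l=0}^sh_i^l\xi_l$ for $i\in[k]$. Let $\Gamma$ be an abelian group of order at most $n$, and let $J\subset[k]$ satisfy $|J|+n\le s$.

For $i\in J$, let $\cB_i\subset V$ have positive measure. For $i\notin J$, let $\phi_i\colon V\to\Gamma$ and $w_i\colon V\to[0,1]$ be measurable, and suppose that $\phi_i=a_i$ on a set of positive measure. Then, with positive probability, $\pi_i\in\cB_i$ for all $i\in J$,
\[
\sum_{i\notin J}\phi_i(\pi_i)=\sum_{i\notin J}a_i,\qquad\text{and}\qquad\sum_{i\notin J}w_i(\pi_i)\ge\sum_{i\notin J}\int_Vw_i-n .
\]
\end{lemma}

\begin{proof}
Call $u\in\Gamma$ a \emph{jump} of $\phi_i$ if there are $\eta\in V$ arbitrarily close to $0$ for which $\{v:\phi_i(v+\eta)-\phi_i(v)=u\}$ has positive measure. Suppose that all jumps of $\phi_i$ lie in a subgroup $H$. Then the translations preserving $\phi_i\bmod H$ almost everywhere form an open subgroup of $V$, hence all of $V$. So $\phi_i\equiv a_i\bmod H$ almost everywhere.

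\emph{Choice of indices.} Let $n(H)$ be the number of $i\notin J$ for which $\phi_i$ has a jump outside $H$. Choose a subgroup $H$ minimizing $n(H)+|H|$, and let $J_1$ be the set of these $n(H)$ indices. Comparison with $\Gamma$ gives $|J_1|+|H|\le n$. Comparison with a proper subgroup $H'\subset H$ shows that at least $|H|-|H'|$ indices outside $J\cup J_1$ have a jump in $H\setminus H'$.

We construct a set $J_2$ of indices outside $J\cup J_1$, and jumps $u_l$ of $\phi_l$ for $l\in J_2$, such that
\begin{equation}\label{subsetsums}
\sum_{l\in J_2}\{0,u_l\}=H,\qquad|J_2|<|H|.
\end{equation}
Start with $J_2=\emptyset$. Suppose that the current sumset $S\subset H$ satisfies $|S|>|J_2|$ and $S\ne H$. Its stabilizer $H'$ is a proper subgroup of $H$, and $|J_2|<|S|\le|H|-|H'|$. Hence some unused index has a jump in $H\setminus H'$. Adjoining it enlarges $S$, so the process ends with (\ref{subsetsums}). Put $I=J\cup J_1\cup J_2$. Then $|J_1|+|J_2|\le n-1$ and $|I|<s$.

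\emph{Moves.} For $l\in I$ put $P_l(X)=\prod_{i\in I\setminus\{l\}}(X-h_i)$. Given $\theta_l\in V$, the $l$-th \emph{move} adds to $(\xi_0,\dots,\xi_s)$ the coefficient vector of $P_l$ multiplied by $\theta_l$. It preserves the measure and adds $P_l(h_i)\theta_l$ to $\pi_i$. Among the indices in $I$ it affects only $l$.

Since $V$ is compact and connected, multiplication by a non-zero integer is surjective on $V$, and therefore open. It follows that the homomorphism $(\xi_l)\mapsto(\pi_i)_{i\in I}$ is surjective. The same argument applies to any set of at most $s+1$ indices, so any $s+1$ of the $\pi_i$ are independent and Haar distributed.

By openness we can choose arbitrarily small $\theta_l$, $l\in J_2$, such that
\[
\cB_l=\{v:\phi_l(v+P_l(h_l)\theta_l)-\phi_l(v)=u_l\}
\]
has positive measure. For $i\in J_1$ put $\cB_i=\{\phi_i=a_i\}$. Condition on the event that $\pi_i\in\cB_i$ for all $i\in I$. Whatever the $\theta_l$ are, this event has positive probability and each $\pi_i$ with $i\notin I$ remains Haar distributed. Hence, with conditional probability at least $1/(2k+1)$,
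\[
\sum_{i\notin I}w_i(\pi_i)\ge\sum_{i\notin I}\int_Vw_i-\frac12,
\]
because the left-hand side lies in $[0,k]$.

Translation is continuous in $L^1(V)$. So if the $\theta_l$ are small enough, then the following holds with conditional probability greater than $1-1/(2k+1)$: for every $i\notin I$, no subset of the moves indexed by $J_2$ changes $\phi_i(\pi_i)$, or changes $w_i(\pi_i)$ by more than $1/(2k)$.

Both events occur together with positive probability. On their intersection we have, almost surely, $\sum_{i\notin J}(\phi_i(\pi_i)-a_i)\in H$. Applying the moves indexed by $J'\subset J_2$ adds exactly $\sum_{l\in J'}u_l$ to this sum. By (\ref{subsetsums}), some fixed $J'$ makes the sum vanish on a set of positive measure. The image of this set under those moves has all the required properties, since the total loss in the weights is at most $(n-1)+\frac12+\frac12$.
\end{proof}

\section{Proof of Propositions \ref{copies} and \ref{model}}

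\subsection*{Proposition \ref{copies}}

\begin{proof}
\emph{Labels.} We first give each $\alpha\in[M]^k$ a label $(m_\alpha,y_\alpha,c_\alpha)\in[K]\times[K]\times[2K]$ so that the following holds.
\begin{itemize}
\item[($*$)] Let $\psi\colon\cV\to\{0,\dots,K\}$, let $m,y\in[K]$, and let $\rho\in[k,kK]$ be an integer. Write $b_i=b_i(\alpha,m+h_iy)$. If at least $M^k/K$ points $\alpha$ satisfy $\max_i\psi(b_i)<K$ and $k\mid\rho+\sum_i\psi(b_i)$, then one of them has the label $\bigl(m,y,(\rho+\sum_i\psi(b_i))/k\bigr)$.
\end{itemize}
Choose the labels independently and uniformly. Each of the points in question receives the required label with probability $1/(2K^3)$. So for fixed $\psi,m,y,\rho$ the probability of failure is at most
\[
\exp\bigl(-M^k/(2K^4)\bigr)=\exp(-M^{k-1}K^2/2).
\]
There are $\exp(O_\cH(M^{k-1}K\log K))$ choices of $\psi,m,y,\rho$. Hence suitable labels exist when $K$ is large.

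\emph{Dilations.} Introduce integer variables $v_0$ and $v_{l,j}$ for $l\in[k]$, $j\in[M]$. Put
\[
d_\alpha=1+A\Bigl(y_\alpha v_0+\sum_lv_{l,\alpha_l}\Bigr),\qquad a_\alpha=m_\alpha v_0-\sum_lh_lv_{l,\alpha_l}.
\]
For a vertex $b=b_i(\alpha,m)$ put
\[
\beta_b=mv_0+\sum_{l\ne i}(h_i-h_l)v_{l,\alpha_l},\qquad\Lambda_b(u)=L_i(u+\beta_b).
\]
Since $AB_i=A_ih_i$, we have the identity
\begin{equation}\label{identity}
d_\alpha\,L_i\Bigl(\frac{u+a_\alpha}{d_\alpha}\Bigr)=\Lambda_b(u)\qquad\text{for }b=b_i(\alpha,m_\alpha+h_iy_\alpha).
\end{equation}
The root of $\Lambda_b$ is $-\beta_b-h_i/A$. These roots are distinct as affine functions of $v$: different $i$ give different constant terms, and different vertices with the same $i$ give different linear parts.

Let $W$ be the product of the primes up to the largest of the numbers $N$, $M^k$, $A$ and $|A_iB_l-A_lB_i|$. We claim that $v\equiv0\bmod W$ can be chosen so that the roots of the $\Lambda_b$ are distinct, and the $d_\alpha$ are positive, square-free and pairwise coprime, with $\omega(d_\alpha)=c_\alpha$.

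Take pairwise coprime square-free integers $e_\alpha$, coprime to $W$, with $\omega(e_\alpha)=c_\alpha-1$. Let $e_*$ be their product. Modulo any $p\nmid W$ the linear parts of the $M^k$ forms $d_\alpha$ are pairwise independent, and $M^k<p$. So for $p\mid e_\alpha$ there is a class of $v$ modulo $p^2$ on which $p$ divides $d_\alpha$ exactly once and divides no other $d_{\alpha'}$. Combine these classes with $v\equiv0\bmod W$, and write $v=v^*+We_*^2v'$.

The $d_\alpha/e_\alpha$ are integral affine-linear forms in $v'$ whose values are coprime to $We_*$. No other prime is a fixed divisor of their product, because fewer than $p$ hyperplanes cannot cover a vector space over $\mathbf F_p$. By Theorem~\ref{GTZ}, these forms are simultaneously prime at some point outside any given finite union of hyperplanes. We may therefore make the primes $d_\alpha/e_\alpha$ distinct, and the roots of the $\Lambda_b$ distinct. This proves the claim, and we fix such a $v$.

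\emph{Fixed prime factors.} Put $r_*=\lceil(r+D)/k\rceil+1$, so that $r_*\ge2KM^k\ge\sum_\alpha c_\alpha$. We impose the following congruences on $u$.
\begin{itemize}
\item For $p\mid W$, choose $u\bmod p$ with $p\nmid\cP(u)$. Since $W\mid\beta_b$, no $\Lambda_b(u)$ is divisible by $p$.
\item For $p\mid d_\alpha$, take $u\equiv-a_\alpha\bmod p$. Lift this class modulo $p^2$ so that no $\Lambda_b(u)$ is divisible by $p^2$. This is possible since $p>N$ and $p\nmid A$.
\item Each $\Lambda_b(u)$ is now divisible by at most $r_*$ of the primes used so far. Bring this number up to exactly $r_*$ with new large primes. Each new prime is made to divide one $\Lambda_b(u)$ exactly once, and no other.
\item Let $p_0$ exceed all the primes used and the absolute values of all pairwise resultants of the $\Lambda_b$. For each remaining $p\le p_0$, choose $u\bmod p$ to avoid the roots of all the $\Lambda_b$.
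\end{itemize}
These conditions hold on a progression $u=u_0+t\prod_{p\le p_0}p^2$. On it we have $\Lambda_b(u)=f_bF_b(t)$, where $f_b$ is a product of $r_*$ distinct primes up to $p_0$, and the forms $F_b$ have property 1.

Suppose that all the $F_b(t)$ are positive and square-free. The number $n_\alpha=(u+a_\alpha)/d_\alpha$ is an integer. By (\ref{identity}), the $L_i(n_\alpha)$ are square-free and coprime to $W$. They are pairwise coprime, since a common prime factor of two of them would divide $W$. So $\cP(n_\alpha)$ is square-free, and
\begin{equation}\label{count}
\omega(\cP(n_\alpha))=kr_*-kc_\alpha+\sum_i\omega\bigl(F_{b_i(\alpha,m_\alpha+h_iy_\alpha)}(t)\bigr).
\end{equation}

Now suppose that the bound in property 2 fails for $r',t,m,y$. Apply ($*$) with $\psi(b)=\min(\omega(F_b(t)),K)$ and $\rho=kr_*-r'\in[k,D+2k]$. We obtain a point $\alpha$ for which (\ref{count}) equals $r'$. Since $r'\notin\cR$ and $n_\alpha\to\infty$ with $t$, this can happen for only finitely many $t$.
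\end{proof}

\subsection*{The unconditional case of Proposition \ref{model}}

\begin{proof}
For each large $K$ choose $r\ge2kKM^k$ as in the hypothesis. Take the forms of Proposition~\ref{copies}, with $p_0$ large in terms of $N$. Put $R=\lceil2\log N\rceil$, which exceeds $k$ for large $K$, and let $x$ be large in terms of all these choices. Choose $t$ uniformly among those $t\sim x$ for which no $F_b(t)$ has a prime factor below $x^{e^{-R}}$.

\emph{Poisson moments.} Fix $\eta\in(0,1)$ and assume $N\ge20/\eta$. Let the $d_b$, $b\in\cV$, be pairwise coprime square-free integers with no prime factor below $x^{e^{-R}}$, and suppose that $d=\prod_bd_b\le x^{1-\eta}$. Apply Lemma~\ref{FL} to the numbers $\prod_bF_b(t)$ with $t\sim x$ and $d_b\mid F_b(t)$ for all $b$. Here $X=x/d$ and $\kappa=N$, the density is $N/p$ for $p>p_0$ and zero otherwise, and we use the level $x^{\eta/2}$. The parameter $u$ of that lemma is at least $\eta N^2/2\ge10N$, and the remainders total $O(x^{2\eta/3})$. Comparing with $d=1$, we find
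\begin{equation}\label{typeI}
\Prob\bigl(d_b\mid F_b(t)\text{ for all }b\bigr)=\frac{1+O(e^{-N})}d .
\end{equation}
There are $\gg x(\log x)^{-N}$ permitted values of $t$. Only $O(x^{1-e^{-R}})$ of them make some $F_b(t)$ fail to be square-free, so this has probability $o(1)$ as $x\to\infty$.

For $2\le m<R$ let $\omega_m(b)$ count the primes in $[x^{e^{-m-1}},x^{e^{-m}})$ dividing $F_b(t)$. By (\ref{typeI}) with $\eta=\frac12$ and Mertens' theorem,
\begin{equation}\label{poisson}
\E\prod_{b,m}\binom{\omega_m(b)}{l_{b,m}}=\frac{1+O(e^{-N})}{\prod_{b,m}l_{b,m}!}\qquad\text{whenever }\sum_{b,m}l_{b,m}e^{-m}\le\frac12 .
\end{equation}
The main terms are the moments of independent Poisson variables of mean $1$.

Put $Y_b=\omega(F_b(t))$, and $U_{b,s}=\sum_{s\le m<R}\omega_m(b)$ for $C\le s\le k$. At most seven primes $p\ge x^{e^{-2}}$ divide $F_b(t)$. Hence (\ref{poisson}) gives
\begin{equation}\label{variance}
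\E Y_b\ll R,\qquad\E(Y_b-U_{b,s}-s)^2\ll s,
\end{equation}
with absolute implied constants.

\emph{Truncated expansions.} Define
\[
g_{b,s}=\prod_{s\le m<R}\ \sum_{l=0}^m\binom{\omega_m(b)}l(\zeta-1)^l\in\R[G].
\]
Since $C$ is large, $2^{s+2}\sum_{m\ge s}(m+1)e^{-m}\le\frac12$. So (\ref{poisson}) applies to all the products below.

The difference $X^n-\sum_{l\le m}\binom nl(X-1)^l$ equals $(X-1)^{m+1}$ times a polynomial with non-negative coefficients summing to $\binom n{m+1}$. With $\rho_m=2^{m+1}\binom{\omega_m(b)}{m+1}$ we therefore have
\[
\|g_{b,s}-\zeta^{U_{b,s}}\|\le\prod_{s\le m<R}(1+\rho_m)-1,
\]
and (\ref{poisson}) yields
\begin{equation}\label{error}
\E\|g_{b,s}-\zeta^{U_{b,s}}\|\ll2^s/s! .
\end{equation}

Put $P=2^{s+1}$. Products of the polynomials $\binom Xl$ are non-negative combinations of such polynomials. So $\E\prod_m(1+\rho_m)^{2P}$ is at most twice its Poisson counterpart. Moreover, $1+\rho_m\le3^{\omega_m(b)}$, and $\rho_m=0$ unless $\omega_m(b)>m$. If $\xi$ is a Poisson variable of mean $1$, then
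\begin{equation}\label{moment}
\E\|g_{b,s}\|^{2P}\le2\prod_{m\ge s}\bigl(1+\E\,3^{2P\xi}\one_{\xi>m}\bigr)\le2\exp\bigl(\E\,\xi3^{2P\xi}\bigr).
\end{equation}
This bound does not depend on $K$.

For distinct vertices $b_1,\dots,b_P$ and $a\in G$, (\ref{poisson}) also gives
\[
\E\prod_{l=1}^P\Bigl(g_{b_l,s}(a)-\frac1k\Bigr)=\Bigl(\bar g(a)-\frac1k\Bigr)^P+O\bigl(e^{-N}(1+e^{2R})^P\bigr),
\]
where $\bar g=\prod_{s\le m<R}\sum_{l\le m}(\zeta-1)^l/l!$. At $\zeta=1$ this product equals $1$. At any other $k$-th root of unity $\chi$ its factors tend to $e^{\chi-1}$, which has modulus less than $1$. So $\bar g(a)\to1/k$ as $R\to\infty$. Since $e^R\ll N^2$, we conclude that
\begin{equation}\label{uncorrelated}
\E\prod_{l=1}^P\Bigl(g_{b_l,s}(a)-\frac1k\Bigr)\longrightarrow0\qquad(K\to\infty),
\end{equation}
uniformly in the vertices.

\emph{The limiting system.} Choose $\alpha\in[M]^k$ and $m_0\in[K]$ uniformly, independently of each other and of $t$. To each integer $m$ with $|m|\le K$ attach the data
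\[
\bigl(Y_b\bmod k,\ U_{b,s}\bmod k,\ g_{b,s}\bigr),\qquad b=b_i(\alpha,m_0+m),
\]
for all $i$ and $s$. These random sequences are tight by (\ref{moment}), and replacing $m_0$ by $m_0+1$ changes their laws by $O(1/K)$. Along a subsequence they therefore converge in law to a stationary process indexed by $\Z$. Let $(X,\mu_*,T)$ be its shift system, and let $Y_i,U_{i,s},g_{i,s}$ be the coordinates at $m=0$.

Fix $y\ge1$. By property 2 of Proposition~\ref{copies} and (\ref{variance}), the probability that $\sum_iY_{b_i(\alpha,m_0+h_iy)}\bmod k$ lies in $E$ is $O_k(R/K)+o(1)$. This tends to $0$. So (M1) holds for $\mu_*$, and hence for almost every ergodic component.

Next put $f=g_{i,s}(a)-1/k$. By (\ref{moment}), $f\in L^{2P}(\mu_*)$ and the products in (\ref{uncorrelated}) are uniformly integrable. Thus a product of $P$ distinct shifts of $f$ has integral zero. Let $f_l=f\one_{|f|\le l}$. By H\"older's inequality, the corresponding integrals for $f_l$ have modulus at most $P\|f-f_l\|_P\|f\|_P^{P-1}$. Cubes with two coinciding vertices have density zero in the averages of Theorem~\ref{HK}(1). By bounded convergence, the mean of $\hk{f_l}_{s+1}^P$ over the ergodic components tends to $0$. Along a subsequence of $l$, we then have $\hk{f_l}_{s+1}\to0$ and $f_l\to f$ in $L^2$ in almost every component. This proves (M2) for almost every component.

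Finally, (\ref{variance}) and (\ref{error}) show that for $\mu_*$ the left-hand side of (M3) is
\[
\ll k\sum_{j<\nu}s_j^{-1/5}\ll kC^{-1/5}.
\]
Since $C$ is large, Markov's inequality gives (M3) for a set of components of measure at least $9/10$.
\end{proof}

\subsection*{The Elliott--Halberstam case of Proposition \ref{model}}

\begin{proof}
By (\ref{error}) and Markov's inequality, (M4) holds for a set of components of measure at least $9/10$, provided that $\sigma$ is large. It remains to prove (M5) for almost every component. Let $\chi$ be as in (M5), and put
\[
\Phi(u)=1+\sum_{l\ge1}\frac{(\chi-1)^l}{l!}\int_{\substack{t_1,\dots,t_l\ge1\\t_1+\dots+t_l\le u}}\frac{dt_1\cdots dt_l}{t_1\cdots t_l}.
\]
The Laplace transform of $\Phi$ is
\[
\frac1\tau\exp\Bigl((\chi-1)\int_1^\infty e^{-\tau t}\frac{dt}t\Bigr).
\]
It continues to the plane slit along the negative real axis. Near $0$ it equals $e^{\gamma(1-\chi)}\tau^{-\chi}(1+O(|\tau|))$, where $\gamma$ is Euler's constant. For $\Re\tau\ge-1$ and $|\tau|\ge1$ it equals $\tau^{-1}+O(|\tau|^{-2})$. Inversion along a Hankel contour, as in the Selberg--Delange method, gives
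\[
\Phi(u)\sim\frac{e^{\gamma(1-\chi)}}{\Gamma(\chi)}u^{\chi-1}\qquad(u\to\infty).
\]
The only point of the unit circle at which $1/\Gamma$ vanishes is $-1$. This is where the parity obstruction appears. As there are fewer than $C$ possible values of $\chi$, and none equals $-1$, we may fix $\sigma$ so that $|\Phi(e^\sigma)|\ge e^{-3\sigma}$ for all of them.

Let $\Delta_b=Y_b-U_{b,\sigma}$. This is the number of primes $p\ge x^{e^{-\sigma}}$ dividing $F_b(t)$, so it is $O_\sigma(1)$. We claim that for distinct vertices $b,b'$ and every $j$,
\begin{equation}\label{pair}
\E\,\one_{\Delta_{b'}=j}\bigl(\chi^{\Delta_b}-\Phi(e^\sigma)\bigr)\longrightarrow0\qquad(K\to\infty).
\end{equation}
Expand $\chi^{\Delta_b}=\sum_d(\chi-1)^{\omega(d)}$, over the $O_\sigma(1)$ square-free divisors $d$ of $F_b(t)$ composed of primes $p\ge x^{e^{-\sigma}}$. Put $\eta=20/N$.

A term with $d>x^{1-\eta}$ occurs only if $F_b(t)$ has no prime factor in $[x^{2\eta},x^{e^{-\sigma}})$. By (\ref{poisson}) and Chebyshev's inequality, this has probability $O(1/\log N)$.

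For $d\le x^{1-\eta}$, consider those $t\sim x$ for which $d\mid F_b(t)$, the number $F_{b'}(t)$ has no prime factor below $x^{e^{-R}}$, and $\Delta_{b'}=j$. Sift the $N-1$ forms other than $F_{b'}$ by Lemma~\ref{FL}, with level $x^{\eta/2}$. The congruences put $F_{b'}(t)$ into primitive residue classes, because the roots are distinct. The density is $(N-1)/(p-1)\le N/p$ for $p>p_0$, and the moduli are $O(x^{1-\eta/2})$. By (\ref{GEH}), with the Cauchy--Schwarz inequality to remove divisor-bounded multiplicities, the remainders summed over $d$ are $O(x(\log x)^{-B})$ for every $B$. Comparing with $d=1$, we get
\[
\Prob\bigl(\Delta_{b'}=j,\ d\mid F_b(t)\bigr)=\frac{1+O(e^{-N})}{\varphi(d)}\Prob(\Delta_{b'}=j)+r_d,\qquad\sum_d|r_d|=o(1).
\]
By Mertens' theorem, $\sum_d(\chi-1)^{\omega(d)}/\varphi(d)$ tends to $\Phi((1-\eta)e^\sigma)$ as $x\to\infty$, and the sum of the absolute values is $O_\sigma(1)$. Since $\Phi$ is continuous, (\ref{pair}) follows.

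By (\ref{pair}), the shifts of $\chi^{Y_i-U_{i,\sigma}}-\Phi(e^\sigma)$ are pairwise orthogonal in $L^2(\mu_*)$. The mean ergodic theorem for $T^h$ now gives $\E[\chi^{Y_i-U_{i,\sigma}}|\cI]=\Phi(e^\sigma)$ in almost every component. This proves (M5).
\end{proof}

\section{Proof of Proposition \ref{sums}}

If $k\le C$, then it is enough to note that (M1) forces $E\ne G$. So assume $k>C$, which means $\nu\ge1$. Null sets are discarded without comment.

\subsection*{Sets of possible values}

For $z\in Z_s$ and $\mathbf z=(z_1,\dots,z_k)\in Z_s^k$ define
\[
\cA_{i,s}(z)=\{a\in G:\E[\one_{Y_i=a}|Z_s](z)>0\},\qquad\Sigma_s(\mathbf z)=\sum_i\cA_{i,s}(z_i).
\]
We identify functions on a factor with their lifts. Then $Y_i\in\cA_{i,s}\subset\cA_{i,s-1}$.

Fix $i$ and $j<\nu$. Let $\cB$ be the set on which $|\cA_{i,s_j}|<k/q_j$, and put $\mathcal D=\cA_{i,s_j}-I_j$. Both are $Z_{s_j}$-measurable, and $|\mathcal D|\le k/2$ on $\cB$. By (M2),
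\[
\frac{\mu(\cB)}2\le\int_\cB\sum_{a\notin\mathcal D}g_{i,s_j}(a)\,d\mu\le\int\bigl(\varepsilon_{i,s_j}+\one_{U_{i,s_j}\notin\mathcal D}\bigr)\,d\mu .
\]
If $U_{i,s_j}\notin\mathcal D$, then $Y_i-U_{i,s_j}\notin I_j$. Therefore, by (M3), the sets
\[
\mathcal G_i=\{|\cA_{i,s_j}|\ge k/q_j\text{ for all }j<\nu\}
\]
satisfy $\sum_i\mu(\mathcal G_i)\ge9k/10$. Put
\[
w_{i,s}=\E[\one_{\mathcal G_i}|Z_s],\qquad\Psi_s(\mathbf z)=\sum_iw_{i,s}(z_i).
\]
Every marginal of $\lambda_s$ is the measure on $Z_s$, so Markov's inequality gives
\begin{equation}\label{typical}
\lambda_s(\Psi_s\ge k/2)\ge4/5 .
\end{equation}

\subsection*{Lowering the degree}

Put $\Theta_0=0$, $\Theta_1=6q_0$, and $\Theta_{j+1}=\Theta_j+2q_js_j$ for $1\le j<\nu$. Then $\Theta_{j+1}\ge6q_j$ for all $j<\nu$. Since $s_1\ll k^{3/5}$ and the $s_j$ decrease geometrically, we have $\Theta_\nu\ll k^{24/25}$. As $k>C$, this gives $\Theta_\nu\le k/2$.

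\begin{lemma}\label{descent}
Let $0\le j\le\nu$. For $\lambda_{s_j}$-almost every $\mathbf z$ with $\Psi_{s_j}(\mathbf z)\ge\Theta_j$, the set $\Sigma_{s_j}(\mathbf z)$ is disjoint from $E$.
\end{lemma}

\begin{proof}
For $j=0$, apply Theorem~\ref{HK}(3) to $f_i=\one_{Y_i=a_i}$, where $a_1+\dots+a_k\in E$. The limit vanishes by (M1), which gives the claim.

Assume the claim for some $j<\nu$, and write $q=q_j$, $s=s_{j+1}=4q$ and $s'=s_j$. Suppose that the claim fails for $j+1$. Then there is $a\in E$ such that $a\in\Sigma_s(\mathbf z)$ and $\Psi_s(\mathbf z)\ge\Theta_{j+1}$ on a set of positive $\lambda_s$-measure.

\emph{Reserving some indices.} Fix $\mathbf z$ in this set and abbreviate $\cA_i=\cA_{i,s}(z_i)$. Call $i$ \emph{active} if $w_{i,s}(z_i)>0$. There are at least $6q$ active indices. For each of them there is a set $\cC_i\subset\cA_i$ with $|\cC_i|\ge k/q$ such that
\[
\E[\one_{\cA_{i,s'}=\cC_i}|Z_s](z_i)>0 .
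\]

Start with a set $I$ of $2q$ active indices. By Lemma~\ref{kneser}, $\sum_{i\in I}\cA_i$ is a union of cosets of a subgroup of index at most $2q$. As long as some index outside $I$ increases the size of this sum, adjoin it to $I$. This happens fewer than $2q$ times, so in the end $|I|\le4q$. Each remaining $\cA_i$ merely translates the sum. Hence
\[
\Sigma_s(\mathbf z)=\sum_{i\in I}\cA_i+\sum_{i\notin I}a_i\qquad\text{for every choice of }a_i\in\cA_i .
\]
Choose a set $J$ of $2q$ active indices outside $I$. Taking $a_i\in\cC_i$ for $i\in J$, we see that $a\in\sum_{i\in J}\cC_i+\sum_{i\notin J}\cA_i$.

There are finitely many possibilities for $J$ and the $\cC_i$, so one choice works on a set of positive measure. Fix it. Let $H$ be the stabilizer of $\sum_{i\in J}\cC_i$. By Lemma~\ref{kneser}, the group $\Gamma=G/H$ has order at most $2q$.

\emph{Lifting through the factors.} For $s\le\ell\le s'$ let $\mathcal S_\ell\subset Z_\ell^k$ be the set defined by
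\begin{gather*}
\E[\one_{\cA_{i,s'}=\cC_i}|Z_\ell](z_i)>0\qquad(i\in J),\\
a\in\sum_{i\in J}\cC_i+\sum_{i\notin J}\cA_{i,\ell}(z_i),\\
\sum_{i\notin J}w_{i,\ell}(z_i)\ge\Theta_{j+1}-2q(\ell-s+1).
\end{gather*}
We have shown that $\lambda_s(\mathcal S_s)>0$. We claim that $\lambda_{\ell-1}(\mathcal S_{\ell-1})>0$ implies $\lambda_\ell(\mathcal S_\ell)>0$.

Take $\mathbf z\in Z_\ell^k$ lying above $\mathcal S_{\ell-1}$. Choose $a_i\in\cA_{i,\ell-1}(z_i)$, for $i\notin J$, with $a-\sum_{i\notin J}a_i\in\sum_{i\in J}\cC_i$. We apply Lemma~\ref{connected} with $V=V_\ell$, degree $\ell$ and $n=2q$. This is allowed since $|J|+2q=s\le\ell$. The data are as follows.
\begin{itemize}
\item For $i\in J$, let $\cB_i$ be the set of $\xi$ with $\E[\one_{\cA_{i,s'}=\cC_i}|Z_\ell](\xi\cdot z_i)>0$.
\item For $i\notin J$, let $\phi_i(\xi)$ be the class modulo $H$ of $a_i$ if $a_i\in\cA_{i,\ell}(\xi\cdot z_i)$. Otherwise let it be the class of the first element of that set, in some fixed ordering of $G$.
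\item For $i\notin J$, let $w_i(\xi)=w_{i,\ell}(\xi\cdot z_i)$.
\end{itemize}
By Theorem~\ref{HK}(2), the sets $\cB_i$ and $\{\phi_i=a_i+H\}$ have positive measure, and $\int w_i=w_{i,\ell-1}(z_i)$. So Lemma~\ref{connected} shows that $(\pi_i\cdot z_i)_i\in\mathcal S_\ell$ with positive probability. By the invariance in Theorem~\ref{HK}(3) and Fubini's theorem,
\[
\lambda_\ell(\mathcal S_\ell)=\int\Prob\bigl((\pi_i\cdot z_i)_i\in\mathcal S_\ell\bigr)\,d\lambda_\ell(\mathbf z)>0,
\]
as claimed.

It follows that $\lambda_{s'}(\mathcal S_{s'})>0$. On $\mathcal S_{s'}$ we have $\cA_{i,s'}(z_i)=\cC_i$ for $i\in J$, and hence $a\in\Sigma_{s'}(\mathbf z)$. We also have $\Psi_{s'}\ge\Theta_j$ there. This is trivial for $j=0$, and for $j\ge1$ it follows from $\Theta_{j+1}-2qs'=\Theta_j$. This contradicts the claim for $j$.
\end{proof}

\subsection*{The unconditional case}

By (\ref{typical}) and Lemma~\ref{descent}, on a set of $\lambda$-measure at least $4/5$ we have
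\begin{equation}\label{final}
\Psi_{s_\nu}(\mathbf z)\ge k/2\qquad\text{and}\qquad\Sigma_{s_\nu}(\mathbf z)\cap E=\emptyset .
\end{equation}
For such $\mathbf z$, at least $k/2\ge2q_{\nu-1}$ indices have $w_{i,s_\nu}(z_i)>0$, and each of these has $|\cA_{i,s_\nu}(z_i)|\ge k/q_{\nu-1}$. By Lemma~\ref{kneser}, the stabilizer of $\Sigma_{s_\nu}(\mathbf z)$ has index at most $2q_{\nu-1}\le C$. Any coset of it contained in $\Sigma_{s_\nu}(\mathbf z)$ is disjoint from $E$. This proves the first assertion of Proposition~\ref{sums}.

\subsection*{The Elliott--Halberstam case}

Assume that the model is strong. Let $q\mid k$ with $3\le q\le C$, and let $\chi=e^{2\pi\mathrm i/q}$. Let $\mathcal N_i$ be the set on which $\cA_{i,\sigma}$ meets more than one coset of $qG$. Outside $\mathcal N_i$, the function $\chi^{Y_i}$ agrees with a $Z_\sigma$-measurable function.

The function $\hat g_i=\sum_ag_{i,\sigma}(a)\chi^{-a}$ satisfies $\E[\hat g_i|Z_\sigma]=0$ by (M2). Hence $\E[(1-\one_{\mathcal N_i})\chi^{Y_i}\hat g_i|\cI]=0$. Since $|\hat g_i-\chi^{-U_{i,\sigma}}|\le\varepsilon_{i,\sigma}$, property (M5) gives
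\[
\E[\one_{\mathcal N_i}|\cI]\ge e^{-3\sigma}-\E[\varepsilon_{i,\sigma}|\cI].
\]
By (M4), we have $\sum_i\E[\varepsilon_{i,\sigma}|\cI](z_i)\le e^{-3\sigma}k/4$ outside a set of $\lambda$-measure at most $4e^{-\sigma}$.

The functions $(\one_{\mathcal N_i}-\E[\one_{\mathcal N_i}|\cI])(z_i)$ are pairwise orthogonal in $L^2(\lambda)$. This follows from Theorem~\ref{HK}(3) and the mean ergodic theorem, because every $T^{h_i-h_l}$-invariant set with $i\ne l$ belongs to $\cI$. By Chebyshev's inequality, their sum has modulus at most $e^{-3\sigma}k/4$ outside a set of measure at most $16e^{6\sigma}/k$.

If $k\ge k_0$, we can therefore choose $\mathbf z$ satisfying (\ref{final}) such that, for every $q$ as above, at least $e^{-3\sigma}k/2>C$ indices have $z_i\in\mathcal N_i$. Since $s_\nu\le\sigma$, the corresponding sets $\cA_{i,s_\nu}(z_i)$ also meet more than one coset of $qG$. By Lemma~\ref{kneser}, the stabilizer of $\Sigma_{s_\nu}(\mathbf z)$ is none of these subgroups $qG$. Its index is at most $C$, so it is at most $2$. This completes the proof of Proposition~\ref{sums}, and with it the proof of Theorem~\ref{MAIN}. \qed

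\end{document}
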